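# Static Einstein–Vlasov spacetimes with any number of black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct static, axisymmetric and asymptotically flat solutions to the Einstein–Vlasov system which contain any given number of non-degenerate black holes. The black holes lie at prescribed points of the axis and have arbitrary small masses. They are kept at rest, with no strut, by a shell of collisionless matter. The metric is smooth, and the distribution function is continuous and compactly supported. The geodesic flow is not assumed to be integrable: the distribution function is built on a Cantor family of invariant hypersurfaces given by a KAM argument. Velocity averaging reduces the loss of derivatives due to small divisors to less than the gain in the field equations.

## 1 Introduction

### 1.1 Relativistic kinetic theory

A star cluster or a dark matter halo is described in general relativity by a function $f\ge0$ on the mass shell. When collisions are neglected, $f$ is constant along timelike geodesics, and the metric solves

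$$\mathrm{Ric}(g)-\tfrac12R(g)\,g=8\pi T,\qquad T_{\alpha\beta}=\int P_\alpha P_\beta\, f\,d\mathrm{vol}.$$

This is the Einstein–Vlasov (EV) system. The particles have mass one and interact only through gravity. The tensor $T$ satisfies the dominant and strong energy conditions. Stationary solutions are the candidates for the final states of gravitational collapse, and we ask how many black holes such a state can contain.

### 1.2 Steady states and the balance problem

Spherically symmetric steady states were constructed by Rein and Rendall [27]. Rein [26] obtained shells, including shells around a black hole. Andréasson, Kunze and Rein [4] found axisymmetric solutions near the Newtonian limit. Jabiri constructed matter shells bifurcating from Schwarzschild [19] and from Kerr [20]. We refer to [2] for a survey. Each of these solutions has at most one black hole.

In vacuum, several black holes cannot be in equilibrium. This is due to Bunting and Masood-ul-Alam [7] in the static case, and to Neugebauer and Hennig [25] for two rotating black holes. It was recently proved for any number of rotating black holes by Han, Khuri, Weinstein and Xiong [14] and by Huang, Li and Zhu [18]. Beig and Schoen [6] exclude static bodies separated by a totally geodesic surface.

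Equilibria are known when a repulsive effect is added. It can be extremal electric charge [15], a positive cosmological constant ([9] numerically, [22, 24] rigorously), or a scalar field with negative energy density ([16], numerically). One can also use an external field and give up asymptotic flatness [5]. Closest in spirit to our construction, Andersson and Schmidt [3] balance a small elastic body in the field of a large one, without horizons.

### 1.3 The main result

**Theorem 1.** *Let $N\ge1$ and $z_1<\dots<z_N$. There exists $M_*>0$ such that, for all $M_1,\dots,M_N\in(0,M_*]$, the EV system has a static axisymmetric solution $(g,f)$ with the following properties.*

1. *The metric is smooth on $\mathbb R\times(\mathbb R^3\setminus\bigcup_i\mathscr H_i)$, where the $\mathscr H_i$ are $N$ disjoint compact segments of the axis. In particular, the axis has no conical singularity. The metric is asymptotically flat: it differs from the Minkowski metric by $O(r^{-1})$, with the corresponding decay of derivatives.*
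2. *The function $f\geq0$ is continuous and constant along timelike geodesics. On each time slice it has compact support, located in a shell which surrounds the $\mathscr H_i$.*
3. *In Weyl coordinates $(W,Z)$ of the vacuum cavity, $\mathscr H_i=\{W=0,\ |Z-z_i|\le M_i\}$. The metric extends smoothly through each $\mathscr H_i$. This segment then corresponds to a non-degenerate bifurcate Killing horizon with spherical sections and Komar mass $M_i$.*

**Remark 1.** The event horizon of an asymptotically flat steady state of the EV system can therefore have any number of components. To our knowledge, no solution of this system with two black holes in equilibrium was known.

**Remark 2.** The black holes are collinear, non-rotating and much lighter than the shell. No reflection symmetry and no bound on the mass ratios is required. We make no claim on stability, nor on the differentiability of $f$.

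## 2 Key ideas of the proof

### 2.1 Main difficulties

1. **A third integral.** The axisymmetric solutions of [4, 20] depend on the energy and the axial angular momentum. Lichtenstein's reflection argument [23] suggests that such matter cannot separate two black holes in weak fields. We start instead from a hollow spherical shell, in which the *total* angular momentum is bounded below.

2. **Non-integrability.** This cut-off has no meaning once spherical symmetry is lost. We replace it by invariant hypersurfaces of the perturbed flow, with rotation numbers in a Cantor set. The idea of building equilibria on non-classical invariants is discussed in the astrophysical literature; see [21].

3. **Loss of derivatives.** For rotation numbers of constant type, the hypersurfaces lose two derivatives with respect to the metric, as in Herman's work [17]. This is exactly what the field equations gain. Velocity averaging [10, 12] recovers a quarter of a derivative, so the linearised system is Fredholm.

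4. **Balance.** We show that small changes in the population of orbits can prescribe the force at $N$ points of the cavity.

### 2.2 Overview of the proof

Section 3 reduces the system, using the Newtonian limit as a parameter as in [4]. Section 4 constructs the spherical shell and Section 5 the invariant hypersurfaces. Section 6 estimates the matter terms. Sections 7 and 8 solve the linear problem and the reduced system. Section 9 recovers the full Einstein equations.

## 3 Preliminaries and basic background material

We use cylindrical coordinates $(\rho,\varphi,z)$ on $\mathbb R^3$, and we write $r=|x|$ and $\Delta_d=\partial_\rho^2+(d-2)\rho^{-1}\partial_\rho+\partial_z^2$.

### 3.1 The static axisymmetric EV system

Let $\varepsilon>0$ be small. We consider metrics

$$g=-e^{2\nu}dt^2+e^{-2\nu}\gamma,\qquad \gamma=e^{2\beta}\big(e^{2\xi}(d\rho^2+dz^2)+\rho^2d\varphi^2\big),\qquad \nu=\varepsilon U .$$

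Such a metric is smooth on the axis if $\nu$, $\beta$ and $\rho^{-2}\xi$ are. We set $W=\rho e^\beta$ and $k=\beta+\xi$.

Let $\mathsf E$ be the conserved energy of a particle and $P_i=\sqrt\varepsilon\,p_i$ its spatial momentum. Up to parametrisation, timelike geodesics are the orbits of

$$H=\frac{\mathsf E^2-1}{2\varepsilon}=\tfrac12a^{ij}p_ip_j+V,\qquad a=e^{4\nu}\gamma^{-1},\quad V=\frac{e^{2\nu}-1}{2\varepsilon}.\tag{3.1}$$

Let $F(x,p)\ge0$ be axisymmetric and invariant under this flow, under $p\mapsto-p$ and under $\varphi\mapsto-\varphi$. Put

$$f=\varepsilon^{-1/2}\mathsf E F,\qquad n=\int F\,dp,\qquad \Pi_{ij}=\int p_ip_jF\,dp .$$

Then $T_{ti}=0$, $\ -\mathrm{tr}_gT=\varepsilon e^{4\nu-3\beta-2\xi}n$ and $T_{ij}=\varepsilon^2e^{4\nu-3\beta-2\xi}\Pi_{ij}$. Define

$$\begin{aligned}\hat s_0&=e^{2\nu}(n+2\varepsilon e^{2\nu}\gamma^{ij}\Pi_{ij}),\\ \hat s_1&=8\pi e^{4\nu-2\beta-2\xi}(\Pi_{\rho\rho}+\Pi_{zz}),\\ \hat s_2&=8\pi e^{4\nu-3\beta-2\xi}(e^{2\xi}\rho^{-2}\Pi_{\varphi\varphi}-\Pi_{\rho\rho}).\end{aligned}\tag{3.2}$$

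Let $G$ be the Einstein tensor of $\gamma$, and from now on let $T$ denote the spatial stress. The Einstein equations read

$$\operatorname{div}(e^\beta\nabla U)=4\pi\hat s_0,\qquad \mathcal E:=G-2\,d\nu\otimes d\nu+|d\nu|_\gamma^2\gamma-8\pi T=0 .\tag{3.3}$$

The invariance of $F$ gives the conservation law

$$\operatorname{div}_\gamma T=-\varepsilon e^{-3\beta-2\xi}\hat s_0\,d\nu.\tag{3.4}$$

The components of $G$ are

$$\begin{aligned}WG_{\rho\rho}&=W_{zz}+k_\rho W_\rho-k_zW_z,& W(G_{\rho\rho}+G_{zz})&=\Delta_2W,\\ WG_{\rho z}&=-W_{\rho z}+k_zW_\rho+k_\rho W_z,& e^{2k}G^\varphi_\varphi&=\Delta_2k .\end{aligned}\tag{3.5}$$

Hence the two equations $\mathcal E_{\rho\rho}+\mathcal E_{zz}=0$ and $e^{2k}\mathcal E^\varphi_\varphi=\mathcal E_{\rho\rho}$ are equivalent to

$$\Delta_4e^\beta=\varepsilon^2\hat s_1,\qquad \mathcal L_\beta\xi=\mathfrak s+\varepsilon^2\hat s_2,\tag{3.6}$$

where

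$$\mathcal L_\beta=\Delta_2-\rho^{-1}\partial_\rho-\beta_\rho\partial_\rho+\beta_z\partial_z,\qquad \mathfrak s=\rho^{-1}\beta_\rho-\beta_{\rho\rho}+\beta_\rho^2-2\nu_\rho^2 .$$

Note that $\mathcal L_0=\rho^2\Delta_5\rho^{-2}$.

### 3.2 Weyl metrics and horizons

Let $\nu$ be harmonic and axisymmetric in the flat space with cylindrical coordinates $(W,\varphi,Z)$. It defines a vacuum metric with $\gamma=e^{2k_W}(dW^2+dZ^2)+W^2d\varphi^2$, where

$$dk_W=W(\nu_W^2-\nu_Z^2)\,dW+2W\nu_W\nu_Z\,dZ.\tag{3.7}$$

The function $k_W$ is constant on each interval of the axis where $\nu$ is smooth. The Schwarzschild potential of mass $M_i$ is

$$\nu_i=\frac12\log\frac{R_++R_--2M_i}{R_++R_-+2M_i},\qquad R_\pm^2=W^2+(Z-z_i\mp M_i)^2 .$$

The following lemma is due to Geroch and Hartle [11].

**Lemma 1.** *Let $\nu=\nu_i+u$, with $u$ smooth and harmonic near $\mathscr H_i$. The jump of $k_W$ along the axis across $\mathscr H_i$ is twice the difference of the values of $u$ at the two ends. If $k_W=0$ on both sides, then $\mathscr H_i$ is a horizon as in point 3 of Theorem 1.*

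*Proof.* Put $W^2=M_i^2(X^2-1)(1-Y^2)$ and $Z=z_i+M_iXY$. Then $u=\tilde u(X^2+Y^2,XY)$ with $\tilde u$ analytic.

Let $\mathcal V$ be the difference between $k_W$ and its Schwarzschild value. By (3.7), it is the sum of a smooth function of $(W^2,Z)$ vanishing at $W=0$ and a primitive of

$$4(1-Y^2)\tilde u_1\,dX+(4XY\tilde u_1+2\tilde u_2)\,dY.$$

So $\mathcal V$ is smooth and constant on each of $Y=\pm1$, and $\mathcal V-2u$ is constant on $X=1$. This gives the jump.

With $R=M_i(X+1)$ and $Y=\cos\vartheta$, the metric is

$$-e^{2u}\Big(1-\frac{2M_i}R\Big)dt^2+e^{2\mathcal V-2u}\Big(\frac{dR^2}{1-2M_i/R}+R^2d\vartheta^2\Big)+e^{-2u}R^2\sin^2\vartheta\, d\varphi^2 .$$

The last two terms are regular at the poles when $\mathcal V=0$ there. Since $e^{2\mathcal V-4u}$ is constant on $R=2M_i$, the Kruskal extension applies after rescaling $t$. The Komar mass is the flux of $\nu$ divided by $4\pi$, which is $M_i$. ∎

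### 3.3 Functional spaces

We write $\|\cdot\|_m$ for the $H^m$ norm. Let $X^m$ be the space of axisymmetric functions in $H^m(\mathbb R^3)$, and $X_2^m$ the space of axisymmetric $\xi$ with $e^{2i\varphi}\xi\in H^m$. We take $m\ge10$ real. Thus $X^m$ is an algebra and $X_2^m$ is a module over it.

**Lemma 2.** *Locally, $X_2^m\subset X^m$. On functions with support in a fixed ball, the Newtonian potentials define bounded maps*

$$\Delta_4^{-1}:X^m\to X^{m+2}_{\rm loc},\qquad \mathcal L_0^{-1}:X_2^m\to X^{m+2}_{2,\rm loc}.$$

*Proof.* By interpolation we may assume that $m$ is an integer. Put $\mathcal D=\rho^{-1}\partial_\rho$ and $x_+=x_1+ix_2$. For axisymmetric $u$ we have $(\partial_1+i\partial_2)^j(x_+^lu)=x_+^{l+j}\mathcal D^ju$. Hence, by Plancherel's theorem,

$$\|x_+^lu\|_{\dot H^m}^2\simeq\sum_{i+j=m}\int|\mathcal D^j\partial_z^iu|^2\rho^{2l+2j+1}\,d\rho\, dz .$$

The inclusion follows from $\mathcal D^j(\rho^2u)=\rho^2\mathcal D^ju+2j\mathcal D^{j-1}u$ and Hardy's inequality.

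Next, $\mathcal D^j\Delta_d=\Delta_{d+2j}\mathcal D^j$. For $(d,l)=(4,0)$ and $(5,2)$, the weight above is respectively $\rho^{-1}$ and $\rho^2$ times the Lebesgue measure of $\mathbb R^{d+2j}$. The Hessian of $v$ on that space controls $\rho^2\mathcal D^2v$, $\rho\mathcal D\partial_zv$ and $\partial_z^2v$. Theorem B therefore gives

$$\|x_+^lu\|_{\dot H^{m+2}}\lesssim\|x_+^l\Delta_du\|_{\dot H^m}$$

for compactly supported $u$. Commutators with radial cut-offs act on $x_+^lu$ as first order operators with smooth coefficients. So this estimate localises, by induction on $m$. ∎

## 4 Trapped orbits in a hollow spherical shell

In this section $H=\frac12|p|^2+U(r)$, with $U$ nondecreasing and $U(0)=0$. We write $L=|x\times p|$ and $\ell=x_1p_2-x_2p_1$. The angle swept between the turning points $r_\pm$ of an orbit of energy $E$ is

$$\Theta(E,L)=\int_{r_-}^{r_+}\frac{L\,dr}{r^2\sqrt{2(E-U)-L^2/r^2}}=:\frac\pi2+L\,B(E,L).$$

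### 4.1 Rotation numbers

Let $\mathcal C_0\subset(0,1)$ be the Cantor set of irrationals whose continued fraction has only the digits 1 and 2. For $y\in\mathcal C_0$ and $j\neq0$, we have $\operatorname{dist}(jy,\mathbb Z)\ge c/|j|$. For a large integer $Q$, put

$$\mathcal C=\Big\{\tfrac12+\tfrac1{2(Q+y)}:y\in\mathcal C_0\Big\}.$$

We equip $\mathcal C$ with a non-atomic probability measure $\mathfrak m$ of full support.

**Lemma 3.** *For $\alpha\in\mathcal C$ and $j\ne0$, we have $\operatorname{dist}(j\alpha,\mathbb Z)\ge c_Q/|j|$. For odd $j$, the constant can be taken independent of $Q$.*

*Proof.* Write $2(j\alpha-i)=j/(Q+y)-j'$ with $j'=2i-j$. If $j'=0$, which requires $j$ even, this is at least $1/(Q+1)$ in size.

Suppose $j'\ne0$ and that the size is less than $1/2$. Then $|j'|(Q+y)\le2|j|$. So the size is $|j-j'Q-j'y|/(Q+y)\ge c/(2|j|)$. ∎

### 4.2 Precession of nearly radial orbits

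Let $I=(1-\delta_0,1+\delta_0)$ and $J=[1-2\delta_0,1+2\delta_0]$. Let $\Phi\geq0$ be smooth and positive exactly on $I$, with $16\sqrt2\,\pi^2\int\Phi=1$. The isotropic steady state $\Phi(H)$ has a potential $U_\infty$ which solves

$$\Delta U_\infty=4\pi\varrho_\infty(U_\infty),\qquad \varrho_\infty(u)=4\pi\int\Phi(E)\big(2(E-u)\big)_+^{1/2}dE .$$

Define

$$B_\infty(E)=\lim_{r'\to0}\Big[\int_{r'}^{r_+}\frac{dr}{r^2\sqrt{2(E-U_\infty)}}-\frac1{r'\sqrt{2E}}\Big].$$

**Lemma 4.** *If $\delta_0$ is small, then $B_\infty>0$ and $(\sqrt E\,B_\infty)'>0$ on $J$.*

*Proof.* Use $u=U_\infty(r)$ as a variable, and set

$$\mathsf g(u)=\frac{2u^{3/2}}{r^2U_\infty'},\qquad \mathsf G(u)=\frac{\mathsf g(u)-\mathsf g(0)}{\sqrt u}.$$

The substitution $u=Et^2$ gives

$$\sqrt{2E}\,B_\infty(E)=\int_0^1\frac{\mathsf G(Et^2)}{t\sqrt{1-t^2}}\,dt .$$

As $\delta_0\to0$, the potential converges to the solution of $\Delta u=(1-u)_+^{1/2}$, in $C^2$ on bounded sets and smoothly near the origin. So $\mathsf g$ converges in $C^1$. It is therefore enough to prove that $\mathsf G,\mathsf G'>0$ on $(0,1)$ for this limit.

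Put $D=u\,d/du$ and

$$\mathsf a=\frac{u\Delta u}{(u')^2},\qquad \mathsf w=\frac32-\mathsf a,\qquad \mathsf y=\frac u{ru'}-\frac12,\qquad \kappa=\frac u{2(1-u)},\qquad Y=\kappa-4\mathsf y-2\mathsf w.$$

The equation gives

$$D\log\mathsf g=\mathsf w,\qquad D\mathsf y=(\tfrac12+\mathsf y)(\mathsf y+\mathsf w),\qquad D\mathsf w=\mathsf aY.$$

Near $u=0$, we find $\mathsf w=\frac3{40}u+\frac{561}{5600}u^2+O(u^3)$ and $\mathsf y=\frac3{40}u+O(u^2)$.

We claim that $D\mathsf w>\mathsf w$ on $(0,1)$. This holds for small $u$. Suppose that equality occurs at a first point. Up to that point $\mathsf w\ge\frac3{40}u$. Hence $\mathsf y\ge\frac3{40}u$, because $D\mathsf y\ge\frac12(\mathsf y+\mathsf w)$. At that point $Y=\mathsf w/\mathsf a\ge\frac23\mathsf w$, so

$$\mathsf w-\mathsf y\le\tfrac38\big(\kappa-\tfrac u2\big)=\tfrac38\kappa u .$$

Using $D\kappa=\kappa+2\kappa^2$, we compute at the same point

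$$\mathsf a^{-1}D(D\mathsf w-\mathsf w)=2\kappa^2-2(\mathsf w-\mathsf y)-4\mathsf y(\mathsf y+\mathsf w)-Y^2 .$$

Recall that $\kappa=4\mathsf y+2\mathsf w+Y$ is a sum of positive terms.

- If $u\ge\frac13$, then $2(\mathsf w-\mathsf y)\le\kappa^2$ and $4\mathsf y(\mathsf y+\mathsf w)+Y^2<\kappa^2$.
- If $u<\frac13$, then $\kappa<\frac14$ and $\mathsf a>1$, so $Y<\kappa/3$. The three subtracted terms are at most $\frac32\kappa^2$, $\frac14\kappa^2$ and $\frac19\kappa^2$.

In both cases the derivative is positive, which is impossible at a first zero. This proves the claim.

Thus $\mathsf w/u$ and $\mathsf g$ are increasing, and $0<\mathsf g(u)-\mathsf g(0)\le\mathsf w(u)\mathsf g(u)$. Therefore $\mathsf G>0$ and $u^{3/2}\mathsf G'=\mathsf w\mathsf g-\frac12(\mathsf g-\mathsf g(0))>0$. ∎

We now fix $\delta_0$ and $\Phi$.

**Lemma 5.** *Let $U$ remain locally bounded in $C^2$ and tend to $U_\infty$ in $C^2_{\rm loc}(\mathbb R^3\setminus\{0\})$, and let $L\to0$. Then, uniformly on $J$,*

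$$B\to B_\infty,\qquad \partial_EB\to B_\infty',\qquad L\partial_LB\to0.$$

*If $U\in C^j$ with $j\geq 2$, then $\Theta\in C^{j-1}$ for small $L>0$.*

*Proof.* Fix a small $r_*>0$. Put $v^2=2(E-U)$ and $\mathsf p=rv$, and let $\mathsf p_*$ be the value of $\mathsf p$ at $r_*$. On $[0,r_*]$ we have

$$\frac{d\log r}{d\log\mathsf p}=1+\mathsf p^2\mathsf k(\mathsf p,E),\qquad \mathsf k=\frac{U'}{rv^2(v^2-rU')}.$$

Hence

$$B=-\frac1L\arcsin\frac L{\mathsf p_*}+\int_0^{\sqrt{\mathsf p_*^2-L^2}}\mathsf k\big(\sqrt{L^2+t^2},E\big)\,dt+\int_{r_*}^{r_+}\frac{dr}{r^2\sqrt{v^2-L^2/r^2}} .$$

The functions $\mathsf k$, $\partial_E\mathsf k$ and $\mathsf p\,\partial_{\mathsf p}\mathsf k$ are controlled by $\|U\|_{C^2}$, and they converge for $\mathsf p>0$. In the last integral, take the square root as a new variable. This integral is then $C^{j-1}$ in $(E,L^2)$, and it converges in $C^1$.

Dominated convergence gives the three limits. Letting $r_*\to0$ in the limiting formula identifies $\lim B$ with $B_\infty$. ∎

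### 4.3 The spherical shell

Given positive functions $L_\alpha(E)$, the distribution function $\Phi(H)\int\mathbf 1_{\{L>L_\alpha(H)\}}\,d\mathfrak m(\alpha)$ has density $\varrho(r,U)$, where

$$\varrho(r,u)=4\pi\iint\Phi(E)\,\mathcal R_+^{1/2}\,dE\,d\mathfrak m,\qquad \mathcal R=2(E-u)-\frac{L_\alpha(E)^2}{r^2}.$$

**Proposition 1.** *For $Q$ large, there exist a smooth radial potential $\bar U$ and a smooth function $L_\alpha(E)$, defined for $E\in J$ and $\alpha$ in an interval containing $\mathcal C$, such that:*

1. *$\Delta\bar U=4\pi\bar n$, where $\bar n=\varrho(r,\bar U)$;*
2. *$\Theta(E,L_\alpha(E))=\pi\alpha$, and $\partial_L\Theta>0$ there;*
3. *$L_\alpha\simeq Q^{-1}$ and $2E\,\partial_EL_\alpha\le(1-c)L_\alpha$, with $c>0$ independent of $Q$.*

*As $Q\to\infty$, $\bar U\to U_\infty$ in $C^1_{\rm loc}$, and $\partial_u\varrho(r,\bar U)\to\varrho_\infty'(U_\infty)$ boundedly for $r>0$.*

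*Proof.* Let $\alpha$ range over the interval corresponding to $y\in[0,1]$. Consider the closed convex set of continuous $L_\alpha(E)$ such that $QL_\alpha-\pi/(2B_\infty)$ has Lipschitz norm in $E$ at most $\delta_1$. By Lemma 4, point 3 holds on this set if $\delta_1$ is small.

Where $\mathcal R\ge0$ and $u\geq0$, we have $L_\alpha^2/r^2\le2E$, so $\partial_E\mathcal R\ge2c$. Consequently

$$\int_J\mathcal R_+^{-1/2}\,dE\le C.\tag{4.1}$$

So $\varrho$ is uniformly Lipschitz in $u$, and it vanishes for small $r$. Taking $\mathcal R$ as the integration variable, we see that $\varrho\to\varrho_\infty$ and $\partial_u\varrho\to\varrho_\infty'$ for $r>0$ as $Q\to\infty$.

The ODE $\Delta U=4\pi\varrho(r,U)$, $U(0)=0$, therefore has a unique solution. It satisfies the assumptions of Lemma 5, uniformly on our set. The equation $\Theta=\pi\alpha$ reads $LB=\pi/(2(Q+y))$. By Lemma 5, it has a unique solution $\tilde L_\alpha(E)$ of order $Q^{-1}$, and $Q\tilde L_\alpha\to\pi/(2B_\infty)$ in $C^1(J)$.

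For $Q$ large, $L_\alpha\mapsto\tilde L_\alpha$ thus maps our set into itself. This map is continuous in the uniform norm, and its image is equi-Lipschitz in $(\alpha,E)$. Schauder's theorem gives a fixed point.

Finally, if $\bar U\in C^j$, then $L_\alpha\in C^{j-1}$. An integration by parts gives

$$\int\Phi\,\mathcal R_+^{1/2}dE=\int_0^\infty\Big(\int_{\mathcal R>s^2}\Phi\,dE\Big)ds.$$

Since $\partial_E\mathcal R\geq 2c$, this shows that $\varrho\in C^{j-1}$. Hence $\bar U\in C^{j+1}$, and $\bar U$ is smooth. ∎

The set $S=\{\bar n>0\}$ is an open spherical shell containing the sphere $r=r_*$. The potential $\bar U$ is constant in the cavity and strictly increasing outside it.

Put $\bar H=\frac12|p|^2+\bar U$ and $\bar\Sigma_\alpha=\{\bar H\in J,\ L=L_\alpha(\bar H)\}$. Since $|p|^2\le2E$, point 3 gives the transversality condition

$$p\cdot\partial_p\big(L-L_\alpha(\bar H)\big)=L_\alpha-|p|^2\partial_EL_\alpha>0\quad\text{on }\bar\Sigma_\alpha.\tag{4.2}$$

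From now on, we subtract the same constant from $\bar U$ and from all energies, so that $\bar U$ vanishes at infinity. We fix a closed shell $S_1$ which is a neighbourhood of $\bar S$. We also fix a radial cut-off $\chi_S$ which equals 1 near $S_1$ and vanishes near a ball $\{r\le r_0\}$.

## 5 Perturbation of trapped geodesics

Let $q=(a,V)$ be smooth on a large closed ball and invariant under rotations about the axis and under $\varphi\mapsto-\varphi$. We take $q$ close to $\bar q=(\mathrm{Id},\bar U)$, and we let $H=\frac12a^{ij}p_ip_j+V$. The word *tame* has the meaning of [13]. All functions of $\alpha\in\mathcal C$ are continuous, and all norms are uniform in $\alpha$.

### 5.1 The return map

In the energy level $E\in J$, consider the section $\{r=r_*,\ dr/dt>0\}$ near $\bar\Sigma_\alpha$. It is parametrised by the position and the tangential momentum $(e_1,p_T)\in T^*S^2$. The return map is exact symplectic and commutes with rotations about the axis. It is a smooth tame function of $q$.

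Put $e_2=p_T/L$, $e_3=e_1\times e_2$ and $\Lambda=L(e_1^z,e_2^z,e_3^z)$, where $e_j^z$ is the vertical component of $e_j$. The map $\Lambda$ identifies the quotient of $T^*S^2\setminus0$ by rotations with $\mathbb R^3\setminus\{0\}$. We have $|\Lambda|=L$ and $\Lambda_3=\ell$. On each level of $\ell$, the reduced symplectic form is $dL\wedge d\theta$, where $\theta=\arg(\Lambda_1-i\Lambda_2)$.

Let $L_{\min}=\min L_\alpha$. Choose a smooth function $\mathfrak c(\ell)$ which equals $|\ell|$ for $|\ell|\ge L_{\min}/2$ and lies between $|\ell|$ and $L_{\min}/2$ elsewhere. Put

$$\zeta=\sqrt{2(L-\mathfrak c(\ell))}\,e^{i\theta}\in\mathbb R^2.$$

Then $(\zeta,\ell)$ are smooth coordinates on $\{L>L_{\min}/2\}$, including on the axis.

The reduced return map $\mathcal P$ preserves $\ell$ and the area form in $\zeta$. By exactness, it also preserves $\oint\zeta\wedge d\zeta$ for closed curves in a level of $\ell$. For $q=\bar q$, it is the rotation by the angle $2\Theta(E,L)$.

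Let $\theta$ and $\mu$ be the longitude and the height on the unit sphere. Let $R$ be the rotation by $2\pi\alpha$, and let $\langle\cdot\rangle$ be the average over rotations. Invariant functions are called *zonal*. We use two facts, for $L^2$-based Sobolev norms.

**(a)** The operator $R_*-1$ is invertible on functions and vector fields of zero average, with a loss of one derivative. This follows from Lemma 3 by Fourier series in $\theta$.

**(b)** An invariant vector field can be written $\mathsf a\,\partial_\theta+\mathsf b\,(1-\mu^2)\partial_\mu$, and the zonal coefficients $\mathsf a,\mathsf b$ lose one derivative. Indeed, near a pole, a planar field $\mathsf b(|x|)\,x$ satisfies

$$\mathsf b(|x|)=\int_0^1s\operatorname{div}(\mathsf bx)(sx)\,ds,$$

and dilation by $s$ has norm $s^{-1}$ on $L^2(\mathbb R^2)$. The coefficient $\mathsf a$ is treated in the same way. Applying this to gradients shows that division by $1-\mu^2$ is tame on zonal functions which vanish at the poles.

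### 5.2 Invariant spheres

Let $\bar K$ be the dilation of $S^2$ onto $\{|\Lambda|=L_\alpha(E)\}$.

**Proposition 2.** *Near $\bar q$, there is a smooth tame map $q\mapsto K=(\zeta,\ell)\in C(\mathcal C;C^\infty(J\times S^2;\mathbb R^3))$ such that $K[\bar q]=\bar K$, the function $\ell$ is zonal, and*

$$\mathcal P\circ K=K\circ R.$$

*Proof.* We use a counterterm, as in the translated curve theorem (see [17]), and a moving frame as in [8]. The unknowns are $\zeta$ and two zonal functions $\ell$ and $\mathsf d$. We apply Theorem A to

$$A(q;\zeta,\ell,\mathsf d)=\mathcal P^\zeta(\zeta,\ell)-(1+\mathsf d)\,\zeta\circ R ,$$

where $\mathcal P^\zeta$ is the $\zeta$-component of $\mathcal P$.

*The counterterm.* The preservation of $\oint\zeta\wedge d\zeta$ gives

$$\mathsf d(2+\mathsf d)\langle\zeta\wedge\partial_\theta\zeta\rangle=-\big\langle A\wedge\partial_\theta\big(2(1+\mathsf d)\zeta\circ R+A\big)\big\rangle .$$

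Here $\langle\zeta\wedge\partial_\theta\zeta\rangle$ is a positive multiple of $1-\mu^2$, and the right side vanishes at the poles. So $\mathsf d$ and $\mathcal P\circ K-K\circ R$ are the images of $A$ under tame families of linear operators. We write $O(A)$ for terms which are linear in $A$ in this sense.

*The frame.* Let $\mathbf n$ be the normal vector with $\det(\partial_\theta K,\partial_\mu K,\mathbf n)=1$. It is smooth at the poles. Since $\det D\mathcal P=1$, there is a vector field $Y_0$ on $S^2$ such that, for all $Y$,

$$D\mathcal P\,DK\,Y=(DK\,R_*Y)\circ R+O(A),\qquad D\mathcal P\,\mathbf n=(\mathbf n+DK\,R_*Y_0)\circ R+O(A).$$

At $\bar K$, the field $Y_0$ is a nowhere vanishing zonal multiple of $\partial_\theta$, because $\partial_L\Theta\neq0$.

*The linearised equation.* Given $h$, we must solve

$$D\mathcal P\,\dot K-\dot K\circ R-(\dot{\mathsf d}\,\zeta\circ R,0)=(h,0)$$

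up to $O(A)$. Write

$$\dot K=DK\,Y+b\,\mathbf n,\qquad (h\circ R^{-1}+\dot{\mathsf d}\,\zeta,0)=DK\,Y'+b'\mathbf n.$$

The equation becomes

$$R_*b-b=b',\qquad R_*(Y+bY_0)-Y=Y'.\tag{5.1}$$

Up to sign, $b'=\ell'(\mu)\,\partial_\theta\zeta\wedge(h\circ R^{-1}+\dot{\mathsf d}\,\zeta)$. By (b), we can choose the zonal function $\dot{\mathsf d}$ so that $\langle b'\rangle=0$. Then (a) determines $b-\langle b\rangle$.

Next we choose $\langle b\rangle$ so that $\langle Y'-bY_0\rangle$ has no $\partial_\theta$-component. It then equals $\mathsf b(1-\mu^2)\partial_\mu$ for some zonal $\mathsf b$. We use (a) to solve the second equation of (5.1) up to this term.

Since $\mathcal P$ preserves $\ell$, the last component of the resulting identity is

$$\dot K_3-\dot K_3\circ R=-\mathsf b(1-\mu^2)\ell'+O(A).$$

Averaging gives $\mathsf b=O(A)$. Then (a) gives $\dot K_3-\langle\dot K_3\rangle=O(A)$. We replace $\dot K_3$ by its average, and we obtain the approximate right inverse required in Theorem A.

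This theorem gives a solution of $A=0$, and then $\mathsf d=0$. ∎

### 5.3 Ansatz for the distribution function

Let $\Sigma_\alpha[q]$ be the union of the orbits through $K(S^2)$, for $E\in J$. It is a smooth invariant hypersurface of phase space, close to $\bar\Sigma_\alpha$. It divides $\{H\in J\}$ into two invariant parts. Let $\Omega_\alpha[q]$ be the part on the side of large $L$.

Let $\psi_1,\dots,\psi_{j_0}$ be functions of $(\alpha,E,\ell)$, smooth in $(E,\ell)$ and compactly supported in $\mathcal C\times I\times\mathbb R$. They will be chosen in Section 7. For small $c\in\mathbb R^{j_0}$, put

$$F=\int\Big(\Phi(H)+\sum_jc_j\psi_j(\alpha,H,\ell)\Big)\mathbf 1_{\Omega_\alpha[q]}\,d\mathfrak m(\alpha).\tag{5.2}$$

This function is nonnegative, invariant and supported over $S_1$.

It is also continuous. To see this, we show that the $\Sigma_\alpha[q]$ are pairwise disjoint. A common point of two of them would give one of two objects. The first is a common invariant circle of $\mathcal P$ with two different rotation numbers. The second is a common fixed point whose eigenvalues are both $e^{\pm2\pi i\alpha}$ and $e^{\pm2\pi i\alpha'}$. Both are impossible, since $\mathcal C\subset(\frac12,1)$. As $\mathfrak m$ has no atoms, continuity follows by dominated convergence.

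Finally, we average $F$ under $p\mapsto-p$ and $\varphi\mapsto-\varphi$. This preserves the above properties and does not change $n$. We include $c$ among the components of $q$, with $c=0$ at $\bar q$, and we define

$$\mathcal T(q)=(n,\Pi).$$

## 6 Regularity of the matter terms

We say that a family of linear operators $T(q)$ has *order $d$* if there is $m_0$ such that, for $\|q-\bar q\|_{m_0}$ small and all integers $m\ge m_0$,

$$\|T(q)u\|_{m-d}\le C_m\big(\|u\|_m+(1+\|q\|_{m+m_0})\|u\|_{m_0}\big).$$

Orders add under composition. By the chain rule and the interpolation inequalities, the following operations have order 0:

- multiplication by a smooth tame function of $q$;
- pull-back by a smooth tame family of submersions;
- integration along compact fibres.

Derivatives, traces, and the operations (a) and (b) have order 1.

**Lemma 6.** *The map $\mathcal T$ is smooth tame, and $D\mathcal T(q)$ has order $7/4$.*

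*Proof.* **Step 1: graphs.** We use the velocity $v=ap$ and its direction $\omega=v/|v|$. By (4.2), $\Sigma_\alpha[q]$ is locally a graph $|v|=w(x,\omega)$, where $w$ is a smooth tame function of $q$. In particular, its projection to $\mathbb R^3$ is a submersion.

After a partition of unity, $\mathcal T$ is a finite sum of terms depending pointwise on $q$ and of terms

$$\int\!\!\int_{S^2}\int_{w(x,\omega)}^\infty\mathsf h\big(\alpha,x,s\omega,q(x)\big)\,ds\,d\omega\,d\mathfrak m,$$

where $\mathsf h$ is smooth and supported in a chart. So $\mathcal T$ is smooth tame.

We denote variations by a dot. Up to terms of order 0, $D\mathcal T(q)\dot q$ is a sum of terms $\iint u\,d\omega\,d\mathfrak m$. Here $u$ is the product of $\dot w$ with a compactly supported smooth tame coefficient.

**Step 2: the return map.** Lift $K$ to a map from $J\times SO(3)$ to the section, and follow the flow for a time $s$ in a bounded interval. This parametrises $\Sigma_\alpha[q]$ by a local diffeomorphism $\Psi$. The projection of $\Psi$ to $\mathbb R^3$ is a submersion. Hence the variation of the Hamiltonian vector field, evaluated along $\Psi$, has order 1 in $\dot q$.

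By Duhamel's formula, the variation of the flow along these orbits also has order 1. This holds both as a function of $s$ and at the return time. The radial momentum on the section is determined by $H=E$. Its variation involves only the trace of $\dot q$ on $r=r_*$. Therefore $\dot{\mathcal P}\circ K$ has order 1.

**Step 3: the hypersurface.** Differentiating $\mathcal P\circ K=K\circ R$ gives (5.1) exactly, with $b'$ and $Y'$ of order 1. By (a), $b-\langle b\rangle$ has order 2.

To treat $\langle b\rangle$, write $Y_0-\langle Y_0\rangle=R_*^{-1}\tilde Y-\tilde Y$, where $\tilde Y$ is smooth tame. Averaging the second equation of (5.1) and using the first one, we get

$$\langle b\rangle\langle Y_0\rangle=\langle Y'-b'\tilde Y\rangle .$$

The right side has order 1. By (b), $\langle b\rangle$ has order 2.

The flow maps vectors tangent to $\Sigma_\alpha[q]$ to tangent vectors. So the normal part of $\dot\Psi$ is a multiple of $b$ plus terms of order 1. Hence $\dot w$ has order 2.

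**Step 4: velocity averaging.** Write the equations of motion as $dx/dt=v$, $dv/dt=\Gamma(x,v)$, where $\Gamma$ depends on $q$ and $\partial q$. The invariance of the graph means that

$$\omega\cdot\nabla_xw+w^{-2}\,\Gamma^\perp\cdot\nabla_\omega w=w^{-1}\,\Gamma\cdot\omega ,$$

where $\Gamma^\perp$ is the part of $\Gamma$ orthogonal to $\omega$. Differentiating in $q$ and localising, we obtain

$$\omega\cdot\nabla_xu=\operatorname{div}_\omega G_1+G_0,$$

with $u$, $G_0$ and $G_1$ all of order 2.

We now follow [10]. Take the Fourier transform in $x$, at a frequency $\varsigma$ with $|\varsigma|\ge1$. Split $\int\hat u\,d\omega$ with a smooth cut-off to the band $|\omega\cdot\varsigma|\le\delta|\varsigma|$. Outside the band, divide the equation by $\omega\cdot\varsigma$ and integrate by parts. This gives

$$\Big|\int\hat u\,d\omega\Big|\lesssim\delta^{1/2}\|\hat u\|_{L^2_\omega}+|\varsigma|^{-1}\delta^{-3/2}\big(\|\hat G_0\|_{L^2_\omega}+\|\hat G_1\|_{L^2_\omega}\big).$$

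With $\delta=|\varsigma|^{-1/2}$, we find

$$\Big\|\int u\,d\omega\Big\|_{m+1/4}\lesssim\|u\|_m+\|G_0\|_m+\|G_1\|_m. \qquad ∎$$

The index $m_0$ in this proof does not depend on the $\psi_j$. We now pass to finite regularity by a telescoping argument; compare [1].

**Proposition 3.** *There are $m_1$ and a neighbourhood of $\bar q$ in $H^{m_1}$ on which $\mathcal T$ extends continuously, with values in $L^2$. For every real $s\ge m_1$, there are $C,\delta_2>0$ such that, on this neighbourhood,*

$$\|\mathcal T(q)-\mathcal T(\bar q)\|_{s-15/8}\le C\|q-\bar q\|_s,\tag{6.1}$$

$$\|\mathcal T(q)-\mathcal T(\bar q)-D\mathcal T(\bar q)(q-\bar q)\|_{s-2}\le C\|q-\bar q\|_s^{1+\delta_2}.\tag{6.2}$$

*Proof.* Increase $m_0$ so that $D\mathcal T$ and $D^2\mathcal T$ are bounded from $H^{m_0}$ to $L^2$, and take $m_1=2m_0+12$. The bound on $D\mathcal T$ gives the extension.

Let $u=q-\bar q$, and let $u_j$ be its smoothing at frequency $2^j$, with $u_0=0$. For an integer $m\ge s-2$, we have

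$$\|u_{j+1}-u_j\|_m\lesssim2^{j(m-s)}\|u\|_s,\qquad \|u_j\|_{m+m_0}\lesssim2^{j(m+m_0-s)}\|u\|_s,\qquad \|u_{j+1}-u_j\|_{m_0}\lesssim2^{-jm_0}.$$

Lemma 6 then gives

$$\|\mathcal T(\bar q+u_{j+1})-\mathcal T(\bar q+u_j)\|_{m-7/4}\lesssim2^{j(m-s)}\|u\|_s .$$

By interpolation, this also holds for $m=s-\frac18$. Summing over $j$ proves (6.1).

The remainder in (6.2) is thus $O(\|u\|_s)$ in $H^{s-15/8}$. By Taylor's formula, it is $O(\|u\|_s^2)$ in $L^2$. Interpolation gives (6.2). ∎

## 7 The linear problem

Fix an integer $m\ge m_1$. Let $Y^m$ be the space of elements of $X^m$ supported in $S_1$, and let $\mathcal G\sigma=-|x|^{-1}*\sigma$.

### 7.1 The linearised density

Let $\mathscr Rh$ be the variation of $n$ at $\bar q$ in the direction $\dot V=\chi_Sh$. The variation of $n$ with respect to $c_j$ is $n_{\psi_j}$, where

$$n_\psi=\int n_{\psi,\alpha}\,d\mathfrak m,\qquad n_{\psi,\alpha}=\int\psi\,\mathbf 1_{\{L>L_\alpha(\bar H)\}}\,dp .$$

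Near $\bar\Sigma_\alpha$, the radial action and $L$ generate an action of the 2-torus. Let $\mathcal X_r$ and $\mathcal X_L$ be its generators. On $\bar\Sigma_\alpha$, the Hamiltonian vector field is

$$\bar{\mathcal X}=\Omega(E)(\mathcal X_r+\alpha\mathcal X_L),$$

and the radial frequency $\Omega$ is bounded below uniformly in $Q$.

To first order, the perturbed hypersurface is $\{L-L_\alpha(H)=b\}$. Its invariance gives $\bar{\mathcal X}b=-\mathcal X_Lh$ at energies in $I$. We obtain

$$\mathscr Rh=\partial_u\varrho(r,\bar U)\,h-\iint\Phi(\bar H)\,b\,\delta\big(L-L_\alpha(\bar H)\big)\,dp\,d\mathfrak m .\tag{7.1}$$

Write $b=b^0+b^1$, where $b^0=-\bar{\mathcal X}^{-1}\mathcal X_Lh$ has zero average on each torus. The remainder $b^1$ is axisymmetric and constant on the tori. It is therefore a function of $(\alpha,E,\ell)$, smooth in $(E,\ell)$.

Split $\mathscr R=\mathscr R^0+\mathscr R^1$, where $\mathscr R^1$ is the contribution of $b^1$. These operators have the following properties.

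- The function $\mathscr R^1h$ is even in $z$, as is $n_\psi$.
- The operator $\mathscr R^0$ is defined without any symmetry of $h$, and it commutes with $O(3)$. Its values are supported in $\bar S$.
- Both $\mathscr R$ and $\mathscr R^0$ have order $7/4$. For $\mathscr R^0$, the function $b^0$ has order 2 by Lemma 3. It solves the same transport equation as $b$, so Step 4 of Lemma 6 applies.

In particular, $\mathscr R\mathcal G$ and $\mathscr R^0\mathcal G$ are compact on $Y^m$.

### 7.2 Odd perturbations

Let $\varkappa$ be the product of $z$ with a fixed nonnegative radial bump supported near $r=r_*$. It accounts for translations along the axis.

**Lemma 7.** *For $Q$ large, the map $(\sigma,\lambda)\mapsto\sigma-\mathscr R^0\mathcal G\sigma-\lambda\varkappa$ is onto from $Y^m_{\rm odd}\times\mathbb R$ to $Y^m_{\rm odd}$.*

*Proof.* Adding the component $\int\varkappa\,\mathcal G\sigma$ gives a Fredholm operator of index zero. It is enough to show that this operator is injective. If $(\sigma,\lambda)$ is in its kernel, then $h=\mathcal G\sigma$ satisfies

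$$\int\varkappa h=0,\qquad \frac1{4\pi}\int|\nabla h|^2+\int h\,\mathscr R^0h=0.\tag{7.2}$$

Consider first the form

$$\frac1{4\pi}\int|\nabla h|^2+\int\varrho_\infty'(U_\infty)h^2.$$

The function $h_0=\partial_zU_\infty$ solves the associated equation and is positive for $z>0$. So, on odd functions, the form equals $\frac1{4\pi}\int h_0^2|\nabla(h/h_0)|^2$. Its potential term is compact on $\dot H^1$, and $\int\varkappa h_0>0$. Hence it is coercive on odd functions with $\int\varkappa h=0$.

We compare (7.2) with this form. By Proposition 1, the coefficient $\partial_u\varrho(r,\bar U)$ tends to $\varrho_\infty'(U_\infty)$ in $L^{3/2}$.

For the nonlocal term, note that $h(-x)=-h(x)$, and that the flow of $\mathcal X_L$ at time $\pi$ is $(x,p)\mapsto(-x,-p)$. So only odd frequencies of $\mathcal X_L$ occur in $h$. By Lemma 3 and Parseval's identity, this term is bounded by

$$C\iiint|\mathcal X_Lh|^2\,\Phi\,\delta(L-L_\alpha)\,dp\,dx\,d\mathfrak m,$$

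with $C$ independent of $Q$. We have $|\mathcal X_Lh|\le r|\nabla h|$. Moreover, by (4.1),

$$\int\Phi\,\delta(L-L_\alpha)\,dp=\frac{4\pi}{r^2}\int\Phi L_\alpha\mathcal R_+^{-1/2}dE\le\frac C{Qr^2}.$$

The nonlocal term is thus $O(Q^{-1})\|\nabla h\|_0^2$. For $Q$ large, (7.2) forces $h=0$, and then $\sigma=0$ and $\lambda=0$. ∎

We now fix $Q$.

### 7.3 Even perturbations

**Lemma 8.** *One can choose finitely many $\psi_j$ so that the map*

$$(\sigma,c)\mapsto\Big(\sigma-\mathscr R\mathcal G\sigma-\sum_jc_jn_{\psi_j},\ \big(\partial_z^{2i}\mathcal G\sigma(0)\big)_{1\le i\le N}\Big)$$

*is onto from $Y^m_{\rm even}\times\mathbb R^{j_0}$ to $Y^m_{\rm even}\times\mathbb R^N$.*

*Proof.* Without the $\psi_j$, the range is closed and has finite codimension. So it is enough to prove the following. Suppose that a functional $\eta$ on $Y^m_{\rm even}$ and numbers $a_i$ satisfy

$$\eta(\sigma-\mathscr R\mathcal G\sigma)+\sum_{i=1}^Na_i\,\partial_z^{2i}\mathcal G\sigma(0)=0,\qquad\eta(n_\psi)=0,\tag{7.3}$$

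for all $\sigma$ and $\psi$. Then $\eta=0$ and $a_i=0$.

**Step 1: $\eta\circ\mathscr R^1=0$.** Since $\mathfrak m$ has full support, $\eta(n_{\psi,\alpha})=0$ for every $\alpha\in\mathcal C$ and every $\psi\in C_c^\infty(I\times\mathbb R)$. This expression is smooth in $\alpha$ on an interval, and $\mathcal C$ has no isolated point. So its derivative also vanishes on $\mathcal C$.

As $\partial_\alpha L_\alpha\ne0$, it follows that $\eta$ annihilates $\int\psi\,\delta(L-L_\alpha)\,dp$. Approximating $\Phi b^1$ by such $\psi$ proves the claim. We may therefore replace $\mathscr R$ by $\mathscr R^0$ in (7.3).

**Step 2: $\eta$ is a finite Legendre sum.** The projection $\Pi_l$ onto spherical harmonics of degree $l$ commutes with $\mathscr R^0\mathcal G$. For $l>2N$, (7.3) shows that $\eta\circ\Pi_l$ annihilates the range of $1-\mathscr R^0\mathcal G$. This range has finite codimension, and the nonzero functionals $\eta\circ\Pi_l$ are independent. So only finitely many of them are nonzero, and

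$$\eta=\sum_{l\le l_0}\eta_l(r)P_l(z/r).$$

**Step 3: $\eta$ vanishes in $S$.** Fix $\alpha\in\mathcal C$, and let

$$\mathcal O=\{(E,y):E\in I,\ 2y>L_\alpha(E)^2\}.$$

For $\mathsf h\in C_c^\infty(\mathcal O)$, take $\psi=-(4\pi)^{-1}|\ell|\,\partial_E\mathsf h(E,\ell^2/2)$. Since $L\ge|\ell|$, the indicator function equals one on the support of $\psi$. We compute

$$n_{\psi,\alpha}=\frac1\rho\int\mathsf h\big(\bar U+y\rho^{-2},y\big)\,dy=:\mathcal N[\mathsf h].$$

We have the identity $\rho^2\mathcal N[\partial_y\mathsf h]=-\mathcal N[\partial_E\mathsf h]$. Moreover, large values of $y$ do not contribute to $\mathcal N$. Apply the identity to the primitive of $\mathsf h$ in $y$, cut off at large $y$. This shows that the range of $\mathcal N$ is stable under multiplication by $\rho^2$.

Hence $\eta$ annihilates $\mathsf a(\rho)\mathcal N[\mathsf h]$ for every smooth $\mathsf a$. Concentrating $\mathsf h$ at $y=y_0$, we see that $\eta$ annihilates

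$$\mathsf a(\rho)\,\mathsf e\big(\bar U+y_0\rho^{-2}\big)\quad\text{whenever}\quad\operatorname{supp}\mathsf e\times\{y_0\}\subset\mathcal O.$$

On $\{\rho,z>0\}$ outside the cavity, $(\rho,\bar U+y_0\rho^{-2})$ is a system of coordinates. Products of this form therefore span a dense set of test functions. So $\eta$ vanishes near every such point for which $(\bar U+y_0\rho^{-2},y_0)\in\mathcal O$.

Every radius $r$ of $S$ satisfies $2r^2(E-\bar U(r))>L_\alpha(E)^2$ for some $\alpha\in\mathcal C$ and $E\in I$. So the sphere of radius $r$ contains such a point, slightly above the equator. By Step 2, all the $\eta_l$ vanish near $r$.

**Step 4: conclusion.** The function $\mathscr R^0\mathcal G\sigma$ lies in $H^m(\mathbb R^3)$ and is supported in $\bar S$. It is therefore a limit of functions compactly supported in $S$, and $\eta$ annihilates it. Now (7.3) gives

$$\eta=\sum_i(2i)!\,a_i\,r^{-2i-1}P_{2i}(z/r).$$

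This vanishes in $S$, so $a_i=0$ and $\eta=0$. ∎

### 7.4 Prescribing the forces

The EV system is invariant under $(g,f)\mapsto(t^2g,t^{-2}f)$, and the origin of $Z$ is arbitrary. It is therefore enough to prove Theorem 1 after translating and dilating the $z_i$.

**Proposition 4.** *After a translation and a dilation, the $z_i$ lie in $(0,r_0/4)$ and the operator*

$$\mathcal A(\sigma,c,\lambda)=\Big(\sigma-\mathscr R\mathcal G\sigma-\sum_jc_jn_{\psi_j}-\lambda\varkappa,\ \big(\partial_z\mathcal G\sigma(0,z_i)\big)_{i\le N}\Big)$$

*has a bounded right inverse, defined on $Y^m\times\mathbb R^N$.*

*Proof.* The first component is onto. Indeed, we solve its odd part by Lemma 7, and then its even part by Lemma 8.

Lemma 8 also gives elements $(\sigma_l,c^l,0)$ in the kernel of the first component, for $1\le l\le N$, such that

$$\mathcal G\sigma_l=\text{const}+z^{2l}+O(z^{2N+2})$$

on the axis. Translate so that all $z_i>0$. Then

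$$\partial_z\mathcal G\sigma_l(0,tz_i)=t^{2l-1}\big(2l\,z_i^{2l-1}+O(t^2)\big).$$

By the Vandermonde formula, this matrix is invertible for small $t>0$. So $\mathcal A$ is onto. ∎

## 8 Solving the reduced system

Put $\tau=\max_iM_i/\varepsilon$. Let $\chi$ be a radial cut-off, equal to 1 for $r\le r_0/2$ and supported in $r<3r_0/4$.

The unknowns are $\mathbf y=(\sigma,c,\lambda)$ and two sources $s_1\in X^m$ and $s_2\in X_2^m$, supported in $S_1$. We assume that $\|\mathbf y\|$ is small and that $\|s_1\|+\|s_2\|\le C_1$. We first build a metric from these data.

### 8.1 Solving for $\beta$

Set $e^\beta=1+\varepsilon^2\Delta_4^{-1}s_1$. By Lemma 2, $\beta=O(\varepsilon^2)$ in $X^{m+2}_{\rm loc}$. At infinity, $\beta=O(\varepsilon^2r^{-2})$, with derivatives.

In the ball $\{r<r_0\}$, the function $W$ is harmonic in $(\rho,z)$. Let $Z$ be its harmonic conjugate, with $Z(0)=0$. Then $x\mapsto(e^\beta x_1,e^\beta x_2,Z)$ is smooth and $O(\varepsilon^2)$-close to the identity.

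The segments $\mathscr H_i$ and the potentials $\nu_i$ are defined in the coordinates $(W,Z)$. By conformal invariance, $\operatorname{div}(e^\beta\nabla\nu_i)=0$ away from $\mathscr H_i$.

### 8.2 Solving for $U$

Set $U=\varepsilon^{-1}\chi\sum_i\nu_i+U'$, where $U'$ is the decaying solution of

$$\operatorname{div}(e^\beta\nabla U')=4\pi(\bar n+\sigma)-\varepsilon^{-1}\big[\operatorname{div}e^\beta\nabla,\chi\big]\sum_i\nu_i .$$

The last term is smooth and $O(\tau)$. Hence $U'=\bar U+\mathcal G\sigma+O(\varepsilon+\tau)$ in $X^{m+2}_{\rm loc}$. Away from the $\mathscr H_i$, we have

$$\operatorname{div}(e^\beta\nabla U)=4\pi(\bar n+\sigma).\tag{8.1}$$

Let $\mathfrak F_i$ be the difference of the values of $U-\nu_i/\varepsilon$ at the two ends of $\mathscr H_i$, divided by $2M_i$. Since $\bar U$ is constant in the cavity,

$$\mathfrak F_i=\partial_z\mathcal G\sigma(0,z_i)+O(\varepsilon+\tau).\tag{8.2}$$

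### 8.3 Solving for $\xi$

In $\{r<r_0\}$, define $k_W$ by (3.7), with $k_W=0$ on the top interval of the axis. Put

$$\xi_{\rm loc}=k_W+\log|\nabla W|-\beta .$$

The metric with coefficients $(\nu,\beta,\xi_{\rm loc})$ is a Weyl vacuum metric. So $\mathcal L_\beta\xi_{\rm loc}=\mathfrak s$ in this ball. On the axis, $\xi_{\rm loc}=k_W$.

Let $k_-$ be the value of $k_W$ on the bottom interval. Near $\operatorname{supp}\nabla\chi$, put

$$\hat\xi=\xi_{\rm loc}-\tfrac12k_-(1-z/r).$$

Then $\rho^{-2}\hat\xi$ is smooth and $O(\varepsilon^2)$. We set $\xi=\chi\xi_{\rm loc}+\xi'$, where

$$\mathcal L_\beta\xi'=(1-\chi)\mathfrak s+\varepsilon^2s_2-[\mathcal L_\beta,\chi]\hat\xi.\tag{8.3}$$

The right side is $O(\varepsilon^2)$ in $X^m_{2,\rm loc}$. Indeed,

$$e^{2i\varphi}(\beta_{\rho\rho}-\rho^{-1}\beta_\rho)=(\partial_1+i\partial_2)^2\beta,\qquad e^{2i\varphi}\nu_\rho^2=\big((\partial_1+i\partial_2)\nu\big)^2,$$

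and the term $\beta_\rho^2$ is similar. After division by $\rho^2$, the right side is $O(\varepsilon^2r^{-6})$ at infinity.

For the unknown $\rho^{-2}\xi'$ on $\mathbb R^5$, the operator is $\Delta_5$ plus small decaying terms of lower order. A Neumann series in weighted Hölder spaces gives a solution with $\rho^{-2}\xi'=O(\varepsilon^2r^{-3})$, with derivatives. Lemma 2 then gives $\xi'=O(\varepsilon^2)$ in $X^{m+2}_{2,\rm loc}$.

If all the $\mathfrak F_i$ vanish, Lemma 1 shows that $k_W=0$ on every interval of the axis. In that case $\hat\xi=\xi_{\rm loc}$, and

$$\mathcal L_\beta\xi=\mathfrak s+\varepsilon^2s_2.\tag{8.4}$$

The three constructions depend continuously on the data, also with $m-1$ in place of $m$. For any real $s\ge m$, sources in $H^s$ give Cartesian metric coefficients in $H^{s+2}$ near $\operatorname{supp}\chi_S$.

### 8.4 The fixed point

Define $(a,V)$ by (3.1), and put

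$$q=\big(\mathrm{Id}+\chi_S(a-\mathrm{Id}),\ \bar U+\chi_S(V-\bar U),\ c\big).$$

By the estimates above,

$$q-\bar q=(0,\chi_S\mathcal G\sigma,c)+O(\varepsilon+\tau)\quad\text{in }H^{m+2}.$$

Define $\hat s_0,\hat s_1,\hat s_2$ by (3.2), with $(n,\Pi)=\mathcal T(q)$. They lie in $X^m$, $X^m$ and $X_2^m$ respectively. This follows from Lemma 2 and the identity

$$e^{2i\varphi}(\Pi_{\rho\rho}-\rho^{-2}\Pi_{\varphi\varphi})=\Pi_{11}-\Pi_{22}+2i\Pi_{12}.$$

**Proposition 5.** *For $\varepsilon$ and $\tau$ small, there are smooth data such that*

$$\bar n+\sigma=\hat s_0+\lambda\varkappa,\qquad s_1=\hat s_1,\qquad s_2=\hat s_2,\qquad \mathfrak F_1=\dots=\mathfrak F_N=0.\tag{8.5}$$

*Proof.* Put

$$\mathcal B=\mathcal A\mathbf y-\big(\bar n+\sigma-\hat s_0-\lambda\varkappa,\ (\mathfrak F_i)_i\big).$$

By (6.2) and (8.2),

$$\|\mathcal B\|\le C\|\mathbf y\|^{1+\delta_2}+C'(\varepsilon+\tau).$$

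By (6.1), $\|\hat s_1\|+\|\hat s_2\|$ is bounded by a constant which does not depend on $C_1$, once $\varepsilon$ and $\tau$ are small. We take this constant as $C_1$. We then choose a small radius $\delta_3$, and finally $\varepsilon$ and $\tau$ small.

Let $\mathcal A^{-1}$ be the right inverse of Proposition 4. The map

$$(\mathbf y,s_1,s_2)\mapsto(\mathcal A^{-1}\mathcal B,\hat s_1,\hat s_2)$$

sends the set $\{\|\mathbf y\|\le\delta_3,\ \|s_1\|+\|s_2\|\le C_1\}$ into itself. This set is convex and weakly compact. On it, weak convergence implies convergence in $H^{m-1}$. So the map is weakly continuous, by Proposition 3 and Section 8.3.

The Schauder–Tychonoff theorem gives a fixed point. It satisfies $\mathcal A\mathbf y=\mathcal B$, and hence (8.5).

If the sources lie in $H^s$, then $q\in H^{s+2}$. By (6.1) and (8.5), the sources then lie in $H^{s+1/8}$. They are therefore smooth. ∎

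## 9 Proof of the main result

Fix a small $\varepsilon$ and an admissible bound $\tau_0$ for $\tau$, and set $M_*=\varepsilon\tau_0$. Take the solution given by Proposition 5.

Since $q$ is smooth, $\mathcal T(q)$ consists of the moments of the function $F$ of Section 5.3. This function is supported over $S_1$, and $\chi_S=1$ near $S_1$. So $F$ is invariant under the flow of the actual Hamiltonian (3.1). Thus $f=\varepsilon^{-1/2}\mathsf EF$ solves the Vlasov equation, and (3.4) holds.

It remains to prove that $\lambda=0$ and $\mathcal E=0$.

**The error field.** By (8.4) and (8.5), equations (3.6) hold. Hence

$$-\mathcal E_{zz}=\mathcal E_{\rho\rho}=e^{2k}\mathcal E^\varphi_\varphi ,$$

and all components of $\mathcal E$ are determined by the Euclidean vector field

$$\mathbf E=\mathcal E_{\rho z}\,e_\rho+\mathcal E_{zz}\,e_z .$$

This field extends smoothly to $\mathbb R^3$. Indeed, in $\{r<r_0\}$ the function

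$$\tilde\xi=\xi-\xi_{\rm loc}=\xi'-(1-\chi)\xi_{\rm loc}$$

is $\rho^2$ times a smooth function. Since $\mathcal E$ vanishes for the Weyl metric, (3.5) gives in this ball

$$W\mathcal E_{\rho\rho}=\tilde\xi_\rho W_\rho-\tilde\xi_zW_z,\qquad W\mathcal E_{\rho z}=\tilde\xi_zW_\rho+\tilde\xi_\rho W_z .\tag{9.1}$$

At infinity, (3.5) and the decay estimates of Section 8 give $\mathbf E=O(r^{-3})$, with derivatives.

**The Bianchi identity.** By (3.4), (8.1) and (8.5),

$$\operatorname{div}_\gamma\mathcal E=-8\pi\varepsilon^2\lambda\,e^{-3\beta-2\xi}\varkappa\,dU .$$

Its $\rho$- and $z$-components are

$$\operatorname{curl}\mathbf E=-\big(\beta_z\mathcal E_{\rho z}+8\pi\varepsilon^2\lambda e^{-\beta}\varkappa U_\rho\big)e_\varphi,\qquad \operatorname{div}(e^\beta\mathbf E)=e^\beta\beta_z\mathcal E_{\rho\rho}-8\pi\varepsilon^2\lambda\varkappa U_z .$$

We have $|\nabla\beta|\lesssim\varepsilon^2(1+r)^{-3}$. The div–curl identity and Hardy's inequality therefore give

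$$\|\nabla\mathbf E\|_0\lesssim\varepsilon^2|\lambda|.$$

Now integrate the divergence equation over $\mathbb R^3$. The flux at infinity vanishes. Moreover, $\int\varkappa U_z$ is close to $\int\varkappa\,\partial_z\bar U>0$. Hence

$$\varepsilon^2|\lambda|\lesssim\|\nabla\beta\|_{L^{6/5}}\|\mathbf E\|_{L^6}\lesssim\varepsilon^4|\lambda| .$$

For $\varepsilon$ small, $\lambda=0$, and then $\mathbf E=0$. The Einstein equations (3.3) hold.

**Conclusion.** By (9.1), $\tilde\xi$ is constant. It vanishes on the axis, so $\tilde\xi=0$. In the cavity, $g$ is therefore the Weyl metric of $\nu$, with $k_W=0$ on every interval of the axis. Lemma 1 gives point 3 of Theorem 1.

The functions $\nu$, $\beta$ and $\rho^{-2}\xi$ are smooth away from the $\mathscr H_i$. They decay like $r^{-1}$, $r^{-2}$ and $r^{-3}$, with derivatives. This gives point 1.

Point 2 was proved in Section 5.3. ∎

## Appendix: Classical results

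**Theorem A** (Hamilton [13], Part III, Theorem 3.3.1). *Let $A(q,u)$ be a smooth tame map between open subsets of tame Fréchet spaces, with $A(\bar q,\bar u)=0$. Suppose that there are smooth tame maps $\mathcal V(q,u)h$, linear in $h$, and $\mathcal Q(q,u)\{h',h\}$, bilinear in $(h',h)$, such that*

$$D_uA(q,u)\,\mathcal V(q,u)h=h+\mathcal Q(q,u)\{A(q,u),h\}.$$

*Then, near $\bar q$, there is a smooth tame map $q\mapsto u(q)$ with $u(\bar q)=\bar u$ and $A(q,u(q))=0$.*

**Theorem B** (Coifman–Fefferman [28]). *Let $\rho$ be the distance to a line in $\mathbb R^d$, and let $|e|<d-1$, so that $\rho^e$ is an $A_2$ weight. Then, for $v\in C_c^\infty(\mathbb R^d)$,*

$$\int|\nabla^2v|^2\rho^e\le C\int|\Delta v|^2\rho^e .$$
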